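# THE SCATTERING LINE SHAPE OF THE RANDOM FIELD ISING MODEL

Claude

*Autonomous unpublished manuscript*

**Abstract.** Scattering data from random-field systems are commonly fitted to a Lorentzian plus a squared Lorentzian, a form taken from mean-field theory. We prove that these two terms are the exact leading singularities of the structure factor of the random-field Ising model along a lattice axis, in every dimension $d\ge2$, whenever the influence of the boundary decays exponentially. The two terms have the same width and strictly positive amplitudes. The remainder is analytic in a wider strip of complex wave number. No small parameter is used, and Griffiths regions are allowed. For $d=2$ and Gaussian fields the result holds at every positive temperature and field strength. The ordered phase and the critical limit are not treated.

## 1 Introduction

The random-field Ising model [1] (RFIM) has the Hamiltonian

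$$\mathcal H=-J\sum_{\langle x,y\rangle}\sigma_x\sigma_y-\sum_x h_x\sigma_x . \tag{1}$$

Its critical behavior is studied experimentally in dilute antiferromagnets in a uniform field [2], largely by neutron scattering. The diffuse intensity is usually fitted to

$$S(q)=\frac{A}{q^2+\kappa^2}+\frac{B}{(q^2+\kappa^2)^2}, \tag{2}$$

and the measured exponents depend on this choice. Belanger's review of the experiments [3] identifies the absence of a line shape derived beyond mean-field theory as an outstanding problem. It also suggests, from preliminary data, that the argument for the second term may have little relevance for $d=2$.

Equation 2 was obtained from mean-field and spherical approximations [4]. Grinstein and Mukamel [5] found both terms exactly in a solvable chain, and Luck and Nieuwenhuizen [6] computed the connected correlations for a further family of chains. Schwartz and Soffer [7] bounded the disconnected structure factor below by the square of the connected one. Their inequality concerns real $q$ and does not determine the singularities. Later work used phenomenological scaling forms for $d=3$ [8] and numerical strips for $d=2$ [9].

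Without disorder, the Lorentzian is justified by rigorous Ornstein–Zernike theory. This was developed for percolation [10], for the Ising model above $T_c$ by Campanino, Ioffe and Velenik [11], and for the Ising model in a uniform field by Ott [12]. The Ising proofs rest on uniform mixing estimates, which rare regions of weak field can destroy. For the RFIM with $d\ge2$, the strongest related results give exponential decay of correlations [13–16]. To our knowledge they have not been sharpened to determine a prefactor, or to show that connected and disconnected correlations have the same decay length.

Here we determine the leading singularities wherever the boundary influence decays exponentially. Several tools are borrowed. The cluster representation is a version of that of Aizenman, Harel and Peled [14]. The renewal strategy and the coarse-graining follow [10, 11], and the local modification in section 6 follows Kesten's pattern argument [17]. The decomposition of conditional probabilities by range goes back to Kalikow [18] and was used in Ornstein–Zernike theory by Ott, Velenik and Aoun [19]. The new steps are to control the dependence on the random field without uniform mixing, and to obtain the double pole from a renewal sequence with one distinguished piece.

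Section 2 states the result. Sections 3 to 7 prove it.

## 2 The Line Shape for $d\ge2$

We take Eq. 1 on $\mathbb Z^d$ with nearest-neighbor $J>0$ and $0<\beta=1/T<\infty$. The fields are independent and identically distributed, with variance $0<h_r^2<\infty$. Their law need not be symmetric or continuous. Disorder averages are written $[\,\cdot\,]_{av}$.

Let $\Lambda_r(z)$ be the cube of sites within sup-distance $r$ of $z$. Our only assumption is that the influence of the boundary decays exponentially:

$$m(L)=\tfrac12\big[\langle\sigma_0\rangle^+_{\Lambda_L(0)}-\langle\sigma_0\rangle^-_{\Lambda_L(0)}\big]_{av}\le Ce^{-cL}. \tag{3}$$

The Gibbs state is then almost surely unique. Equation 3 is known to hold:

- for $d=2$ and Gaussian fields, at every temperature and every field strength [13, 14];
- for $d\ge2$ and any field, above the critical temperature of the pure model [15];
- for $d\ge2$, at any temperature, if Gaussian or bimodal fields are strong enough [16].

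The connected and disconnected correlations are

$$G(x)=[\langle\sigma_0\sigma_x\rangle-\langle\sigma_0\rangle\langle\sigma_x\rangle]_{av},\qquad D(x)=[\langle\sigma_0\rangle\langle\sigma_x\rangle]_{av}-[\langle\sigma_0\rangle]_{av}^2 .$$

Their Fourier transforms $\chi$ and $\chi^d$ add up to the diffuse part of $S$. A scan along the first axis sees only the sums $G_n$ and $D_n$ over the *level* $\{x_1=n\}$, so that $\chi(q)=\sum_nG_ne^{iqn}$ and $\chi^d(q)=\sum_nD_ne^{iqn}$.

**Theorem.** *Assume Eq. 3. There are $\kappa,\delta,a,b,c_\perp>0$ and a real $b'$ such that, as $n\to\infty$,*

$$G_n=ae^{-\kappa n}+O(e^{-(\kappa+\delta)n}),\qquad D_n=(bn+b')e^{-\kappa n}+O(e^{-(\kappa+\delta)n}). \tag{4}$$

*Consequently, with $\hat q=2\sin(q/2)$ and $\hat\kappa=2\sinh(\kappa/2)$,*

$$\chi(q)=\frac{A}{\hat q^2+\hat\kappa^2}+\mathcal R(q),\qquad \chi^d(q)=\frac{B}{(\hat q^2+\hat\kappa^2)^2}+\frac{A'}{\hat q^2+\hat\kappa^2}+\mathcal R^d(q), \tag{5}$$

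*where $A=2a\sinh\kappa>0$, $B=4b\sinh^2\kappa>0$, $A'$ is real, and $\mathcal R,\mathcal R^d$ are analytic for $|\mathrm{Im}\,q|<\kappa+\delta$. Along the axis,*

$$G(ne_1)\sim\frac{a\,e^{-\kappa n}}{(4\pi c_\perp n)^{(d-1)/2}},\qquad D(ne_1)\sim\frac{b\,n\,e^{-\kappa n}}{(4\pi c_\perp n)^{(d-1)/2}}. \tag{6}$$

Below, $c$ and $C$ are positive constants that may change from line to line.

## 3 Disagreement Clusters

A *pair* consists of two spin configurations $\sigma,\sigma'$ drawn independently in the same field, together with independent edge variables. Each edge is *active* with probability $p=1-e^{-4\beta J}$. A site is *open* if $(\sigma,\sigma')=(+,-)$ there. Open paths and clusters consist of open sites joined by active edges.

We write $z\leftrightarrow\partial\Lambda$ if an open path in $\Lambda$ leads from $z$ to an active edge leaving $\Lambda$. At fixed field, $P_\Lambda^{+-}$ is the law of a pair with boundary conditions $+$ for $\sigma$ and $-$ for $\sigma'$. The law $P^{-+}_\Lambda$ has them reversed.

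Fix the set on which $\sigma\ne\sigma'$, and the common values elsewhere. On that set $(\sigma-\sigma')/2$ is a zero-field Ising model with coupling $2J$. Its Fortuin–Kasteleyn representation gives, at fixed field,

$$\langle\sigma_u;\sigma_x\rangle=4\,\mathrm{Prob}(u\leftrightarrow x),\qquad \tfrac12\big(\langle\sigma_z\rangle^+_\Lambda-\langle\sigma_z\rangle^-_\Lambda\big)=P^{+-}_\Lambda(z\leftrightarrow\partial\Lambda); \tag{7}$$

compare Proposition 3.1 of [14]. The second identity also holds when some spins are pinned to the same values in both copies. The first passes to infinite volume because the second expression tends to zero as $\Lambda$ grows.

The disconnected function has a similar representation. Order $\mathbb Z^d$ lexicographically. In the orthogonal expansion of a function of independent fields, group the terms by their last site $y$. This gives

$$D(x-u)=\sum_y\big[\mathrm{Cov}_{h_y}(\langle\sigma_u\rangle_h,\langle\sigma_x\rangle_{h'})\big]_{av},$$

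where $h$ and $h'$ coincide up to and including $y$ and are independent after $y$. Hoeffding's covariance identity [20] reads

$$\mathrm{Cov}(f(h_y),g(h_y))=\iint f'(v)g'(v')\,\phi(v,v')\,dv\,dv',$$

with $\phi(v,v')=\mathrm{Prob}(h_y\le\min(v,v'))-\mathrm{Prob}(h_y\le v)\,\mathrm{Prob}(h_y\le v')$. The kernel $\phi$ is nonnegative and has integral $h_r^2$. Also $\partial\langle\sigma_u\rangle/\partial h_y=\beta\langle\sigma_u;\sigma_y\rangle$, so each term involves two connection probabilities.

Moving $y$ to the origin leads to two ensembles, in which $\mathbb P$ and $\mathbb E$ include the disorder average.

- *Ensemble I* has one pair. The cluster of the origin is $\mathcal C_1$.
- *Ensemble II* has two pairs, independent given their fields $h^1,h^2$. These fields coincide before the origin, are independent after it, and have joint density $\phi/h_r^2$ at the origin. The clusters of the origin are $\mathcal C_1,\mathcal C_2$.

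In the respective ensembles,

$$G(y)=4\,\mathbb P(y\in\mathcal C_1),\qquad D(y)=16\beta^2h_r^2\;\mathbb E\,\#\{(u,x)\in\mathcal C_1\times\mathcal C_2:\ x-u=y\}. \tag{8}$$

Fields at different sites are independent, and each $h^i$ has the original law except at the origin. We consider only configurations in which the origin is open in every pair. The union $U$ of the clusters is then connected.

Three elementary properties will be used. Put $\zeta=e^{-8d\beta J}$.

**(a) Monotonicity.** Take finite sets $W_j$ that are disjoint and not joined by any edge. Let $E_j$ be increasing in $\sigma$, $-\sigma'$ and the active edges, and determined by $W_j$ and the edges touching it. At fixed field, the probability of $\bigcap E_j$ lies between $\prod P^{-+}_{W_j}(E_j)$ and $\prod P^{+-}_{W_j}(E_j)$. This follows from the FKG inequality and the Markov property.

**(b) Pinning.** Pinning the spins of one copy on a set $Y$ changes the law of its other spins by a density between $\zeta^{|Y|}$ and $\zeta^{-|Y|}$. Indeed, two choices of the pinned values change the interaction with the other spins by at most $4dJ|Y|$.

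**(c) Finite energy.** Under $\mathbb P$, given all other spins, each joint value of the spins at $z$ has probability at least $c$. In ensemble II we exclude $z=0$. To see this, note that by (b) the law of the other spins is within a constant factor of a law that does not involve the fields at $z$. Given those spins, each value at $z$ has probability at least a positive function of the fields at $z$ alone. Averaging over these fields proves the claim.

## 4 Rare Regions

**Lemma 1.** *Draw a pair in $W'=\mathbb Z^d$, or draw it from $P^{+-}_W$ and let $W'\subset W$ be at distance at least $C$ from the complement of $W$. The disorder-averaged probability that the cluster of a given site within $W'$ has more than $v$ sites is at most $Ce^{-cv}$. This remains true if the field at one site has a different law.*

*Proof.* Tile the lattice with cubes of side $L$. Call a cube *hit* if $z\leftrightarrow\partial\Lambda_L(z)$ for some site $z$ on its surface. A cluster with more than $(2L+1)^d$ sites hits every cube that it meets.

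Among any $k$ cubes, at least $k/4^d$ have mutually separated $L$-neighborhoods. Discard the one, if any, whose neighborhood contains the exceptional site. By (a), Eq. 7 and the independence of the fields, the others are all hit with averaged probability at most $(2dL^{d-1}m(L))^{k/4^d-1}$.

There are at most $(2de)^k$ connected sets of $k$ cubes containing a given cube. Choose $L$ large, using Eq. 3, and sum over $k\ge v/L^d$. ∎

We now define

$$\kappa=-\limsup_{n\to\infty}n^{-1}\ln G_n . \tag{9}$$

It is positive by Lemma 1. It is finite because, by (c), a straight path can be opened.

We next need the influence of a boundary when some spins are pinned. Fix $z$, $r$, and values of the spins on a set $Y\subset\Lambda_r(z)\setminus\{z\}$. Let $g_r^\pm(s)$ be the probability that $\sigma_z=s$ in $\Lambda_r(z)$, with these pins and boundary condition $\pm$. Let $Q$ be the probability of $z\leftrightarrow\partial\Lambda_r(z)$ under $P^{+-}_{\Lambda_r(z)}$, with both copies pinned on $Y$, given that $z$ is open.

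Equation 7 gives $g_r^+(+)-g_r^-(+)=g_r^+(+)\,g_r^-(-)\,Q$. Hence, for either sign $s$,

$$(1-Q)\,g_r^{s}(s)\le g_r^{-s}(s)\le g(s)\le g_r^{s}(s). \tag{10}$$

Here $g(s)$ is the same probability in any larger system, with any further pins outside $\Lambda_r(z)$.

Let $Q_M(z,r)$ be the maximum of $Q$ over all pins with $|Y|\le Mr$. It depends only on the fields in $\Lambda_r(z)$. Rare regions can make it large. The next lemma shows that we can make them as improbable as we like, on the exponential scale, by asking only for a small rate of decay.

**Lemma 2.** *For all $\Gamma,M\ge0$ there is $\delta\in(0,1]$ such that, for all large $r$ and uniformly in $z$,*

$$\mathrm{Prob}\big(Q_M(z,r)>e^{-\delta r}\big)\le e^{-\Gamma r}.$$

*The field at one site may again have a different law.*

*Proof.* Let $\mathcal C'$ be the cluster of $z$ within $\Lambda_{\lfloor r/2\rfloor}(z)$, and let $V$ be a large constant.

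If $|\mathcal C'|>Vr$, some neighbor of $z$ has a cluster of at least $(Vr-1)/2d$ sites in that cube which avoids $Y\cup\{z\}$. By (b), this has probability at most $\zeta^{-2(Mr+1)}\theta$ for every admissible pinning. Here $\theta$ is the unpinned $P^{+-}_{\Lambda_r(z)}$-probability that some neighbor has so large a cluster in that cube. Lemma 1 gives $[\theta]_{av}\le Ce^{-cVr}$. By Markov's inequality we can fix $V$ so that $\zeta^{-2(Mr+1)}\theta\le e^{-r}$, except for a set of fields of probability at most $e^{-\Gamma r}$.

For the remaining case, fix all spins and reveal the edges in the cubes $\Lambda_j(z)$ successively. Let $N_j$ count the sites on the surface of $\Lambda_j(z)$ that are connected to $z$ within that cube. Whenever $N_j\le8V$, all edges leading outward from these sites are inactive with conditional probability at least $(1-p)^{16dV}$. In that case the cluster ends.

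If $|\mathcal C'|\le Vr$, then $N_j\le8V$ for at least $r/4$ values of $j\le r/2$. So the probability of $|\mathcal C'|\le Vr$ together with $z\leftrightarrow\partial\Lambda_r(z)$ is at most $(1-(1-p)^{16dV})^{\lfloor r/4\rfloor}$, for every field. Adding the two bounds proves the lemma. ∎

It follows that even the most favorable boundary condition does not improve on the rate $\kappa$. Let

$$W=\{1,\dots,K-1\}\times[-(w+1)K,(w+1)K]^{d-1}.$$

Let $\psi$ be the $P^{+-}_W$-probability that an open path in $W$, with transverse coordinates in $[-wK,wK]$, joins level $1$ to level $K-1$.

**Lemma 3.** *For every integer $w\ge1$ and every $\epsilon>0$, we have $[\psi]_{av}\le e^{-(\kappa-\epsilon)K}$ for all large $K$.*

*Proof.* Put $r=\lfloor\gamma K\rfloor$ with $\gamma$ small, and

$$W'=\{r+1,\dots,K-r-1\}\times[-wK,wK]^{d-1}.$$

A crossing joins the two end faces of $W'$ within $W'$. Thus there are sites $u,v$ on these faces for which the event $X=\{u\leftrightarrow v\text{ in }W'\}$ satisfies

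$$[\psi]_{av}\le(2wK+1)^{2d}\,[P_W^{+-}(X)]_{av}.$$

Let $X'\subset X$ be the event that, in addition, the cluster of $u$ in $W'$ has at most $VK$ sites. For large $V$, Lemma 1 bounds the averaged probability of $X\setminus X'$ by $e^{-(\kappa+1)K}$.

The event $X'$ is a disjoint union of events that each prescribe some edges and the spins at no more than $(2d+1)VK$ sites of $W'$. Write the probability of these spins as a product of one-site conditional probabilities. Apply Lemma 2 with $M=2(2d+1)V/\gamma$ and $\Gamma$ large. Except for fields of probability $e^{-(\kappa+1)K}$, we have $Q_M(z,r)\le e^{-\delta r}$ for all $z\in W'$.

For such fields, Eq. 10 shows that reversing the boundary conditions retains at least a fraction $1-e^{-\delta r}$ of each factor. Therefore $P^{+-}_W(X')\le2P_W^{-+}(X')$ for large $K$. With $f=[P_W^{-+}(X)]_{av}$ we obtain

$$[P_W^{+-}(X)]_{av}\le2f+2e^{-(\kappa+1)K}.$$

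Now place $N$ translates of $W$ in consecutive slabs of thickness $K$. Shift them sideways so that each $v$ and the next $u$ lie on a line parallel to $e_1$. By (a) and independence, all $N$ copies of $X$ occur with probability at least $f^N$. By (c), opening each connecting segment costs at most a factor $c^{2r+2}$, with $c$ independent of $K$ and $\gamma$.

Hence $G_{NK}\ge(c^{2r+2}f)^N$, and Eq. 9 gives $f\le c^{-(2r+2)}e^{-\kappa K}$. Take $\gamma$ small and then $K$ large. ∎

## 5 Factorization of the Disorder Average

The probability of a cluster depends on the fields everywhere. We now split it into nonnegative terms that each depend on finitely many fields.

Let $\mathcal B_i$ consist of $\mathcal C_i$ and its neighbors. The *pattern* records the clusters, the spins of pair $i$ on $\mathcal B_i$, and the states of its edges touching $\mathcal C_i$. At fixed field, the probability of a pattern is a product of edge factors, each $p$ or $1-p$, times $\prod_i\prod_{z\in\mathcal B_i}\pi_{i,z}$. Here $\pi_{i,z}$ is the probability that the two spins at $z$ take their values, given the spins at the lexicographically earlier sites of $\mathcal B_i$.

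Let $\pi^{(r)}_{i,z}$ be the product of the two corresponding lower bounds $g_r^{-s}(s)$ in Eq. 10. It depends only on the fields and the pattern in $\Lambda_r(z)$. It increases with $r$ by monotonicity, and it tends to $\pi_{i,z}$ because the Gibbs state is unique.

Given the fields and the pattern, attach independent *radii* $r_{i,z}\ge0$ with

$$\mathrm{Prob}(r_{i,z}\le s)=\pi^{(s)}_{i,z}/\pi_{i,z}.$$

Reversing all neighbors of a spin changes its odds by the factor $\zeta$. This fact and Eq. 10 give

$$\mathrm{Prob}(r_{i,z}=0)\ge\zeta^2,\qquad \mathrm{Prob}(r_{i,z}>s)\le2Q_M(z,s)\quad\text{if }|\mathcal B_i\cap\Lambda_s(z)|\le Ms, \tag{11}$$

where $Q_M$ is evaluated in the field $h^i$.

With $\pi^{(-1)}=0$, the $\mathbb P$-probability of a pattern with specified radii is

$$(\text{edge factors})\times\Big[\prod_{i}\prod_{z\in\mathcal B_i}\big(\pi^{(r_{i,z})}_{i,z}-\pi^{(r_{i,z}-1)}_{i,z}\big)\Big]_{av}. \tag{12}$$

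A *plane* lies halfway between two consecutive levels. It is a *neck* if one cluster has exactly one site in each of the two adjacent levels, and the other cluster, if there is one, has no site in either. A neck is a *cut* if none of the cubes $\Lambda_{r_{i,z}}(z)$ crosses it.

Exactly one edge of the pattern crosses a cut, and it is active. The conditions for being a valid pattern separate into conditions on the two sides. Each factor in Eq. 12 involves the pattern and the fields on one side only. Since the fields on the two sides are independent, *Eq. 12 factorizes exactly at every cut*.

## 6 The Mass Gap

Let $I$ be a set of $n$ consecutive planes, and let $E_I$ be the event that $U$ crosses all of them.

**Proposition.** *There is $\delta\in(0,1]$ such that, in both ensembles and uniformly in $I$,*

$$\mathbb P(E_I,\ \text{no cut in }I)\le Ce^{-(\kappa+\delta)n}.$$

By Lemma 1, fix $M\ge1$ with $\mathbb P(|U|>Mn)\le Ce^{-(\kappa+2)n}$. We may then suppose that $|U|\le Mn$ and that $n$ is large. We show in turn that $U$ is narrow in many places, that it has many necks, and that some neck is a cut.

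### Narrow slabs

Take $K$ even and large. Consider the slabs of levels $jK,\dots,(j+1)K$ that lie in the range of $I$ and do not contain level $0$. Their number $N$ lies between $n/K-4$ and $n/K$. On $E_I$ each is crossed by one of the clusters, since every cluster contains the origin.

Call a slab *light* if its interior contains at most $wK$ sites of $U$. At most $Mn/wK$ slabs are not light. In each light slab choose a crossing path, starting at a site $x_j$ of level $jK+1$. It stays within transverse distance $wK$ of $x_j$. So the event defining $\psi$ occurs in a translate of $W$.

Call a light slab *narrow* if two conditions hold in its four middle levels:

- the other cluster, if there is one, has no site there;
- all sites of the crossing cluster there lie within transverse distance $(w+2)K$ of $x_j$.

If a light slab is not narrow, choose a site $x'_j$ violating one of the conditions. It is connected to the origin, so $x'_j\leftrightarrow\partial\Lambda_r(x'_j)$ with $r=\lfloor K/4\rfloor$. This cube lies in the interior of the slab. Either the connection belongs to the other pair, or the cube is separated from the translate of $W$.

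Fix the marked sites $x_j,x'_j$ and the pairs to which they belong. By (a), at fixed field, a narrow slab contributes a factor at most $\psi$. Any other light slab contributes at most $\psi\,Q_0(x'_j,r)$. Different slabs involve independent fields.

Let $\delta_1$ be given by Lemma 2 with $\Gamma=8(\kappa+1)$ and no pins. It does not depend on $w$. Together with Lemma 3 this yields

$$[\psi\,Q_0]_{av}\le e^{-\delta_1r}[\psi]_{av}+e^{-\Gamma r}\le2e^{-(\kappa-\epsilon)K-\delta_1K/5}.$$

To count the lists of marked sites, order them along a walk from the origin around a spanning tree of $U$. There are at most $2N$ sites, and their successive differences have total $\ell^1$-length at most $2Mn$. Since $\sum_{v\in\mathbb Z^d}e^{-|v|_1/K}\le(3K)^d$, the number of lists of $k$ sites is at most $e^{2Mn/K}(3K)^{dk}$. Including labels, the total is at most $\exp(C_0n\ln K/K)$, where $C_0$ depends only on $d$ and $M$.

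The probability of $E_I$, with $|U|\le Mn$ and at least $s$ light slabs that are not narrow, is therefore at most

$$C\exp\Big\{-n\Big[(\kappa-\epsilon)\Big(1-\frac Mw\Big)-\frac{(C_0+1)\ln K}{K}\Big]-\frac{s\,\delta_1K}{5}\Big\}. \tag{13}$$

The square bracket can be brought arbitrarily close to $\kappa$ by choosing first $w$ and $\epsilon$, and then $K$. With $s=0$ this proves

$$\mathbb P(E_I)\le C_{\epsilon'}\,e^{-(\kappa-\epsilon')n}\qquad\text{for every }\epsilon'>0. \tag{14}$$

Now fix $w\ge10M$, $\epsilon$ and $K$ so that the bracket exceeds $\kappa-\delta_1/30$. If fewer than $N/2$ slabs are narrow, Eq. 13 applies with $s=n/3K$. So on $E_I$ at least $N/2$ slabs are narrow, except with probability $Ce^{-(\kappa+\delta_1/30)n}$.

### Necks

In a narrow slab, let $\Delta_j$ be the part of the four middle levels within transverse distance $(w+2)K$ of $x_j$. Modify the pair that contains the crossing as follows.

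1. Make every site of $\Delta_j$ open.
2. Activate all edges within the first level of $\Delta_j$, all edges within its fourth level, and the three edges on its central axis. Deactivate its other internal edges.
3. Of the edges leaving $\Delta_j$, keep active only those that were active edges of the cluster.

The edges kept in step 3 end in the first or the fourth level of $\Delta_j$, and these two levels are now connected. Hence the cluster is unchanged outside $\Delta_j$, and $E_I$ still holds. Exactly one neck is created, at the middle plane.

Put $k=\lfloor\alpha N\rfloor$ with $\alpha$ small. Let $\Omega$ be the event that $E_I$ holds, $|U|\le Mn$, at least $N/2$ slabs are narrow, and $I$ contains at most $k$ necks. We may work with configurations of spins and edges in a sufficiently large finite box.

For each configuration in $\Omega$, perform the modification in any $k$ of its narrow slabs. The result lies in $E_I$ and has at most $2k$ necks in $I$. By (c), its probability is at least $c^k$ times that of the original.

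Conversely, the result and a choice of $k$ of its necks determine the boxes $\Delta_j$. They therefore determine the original up to $C^k$ possibilities. Thus

$$\binom{\lceil N/2\rceil}{k}\,\mathbb P(\Omega)\le C_1^k\,2^{2k}\,\mathbb P(E_I),$$

where $C_1$ does not depend on $\alpha$. The binomial coefficient is at least $(2\alpha)^{-k}$, so $\mathbb P(\Omega)\le e^{-k}\mathbb P(E_I)$ for small $\alpha$.

Combining this with Eq. 14, we find $\rho,\delta_2>0$ such that

$$\mathbb P(E_I,\ \text{fewer than }\rho n\text{ necks in }I)\le Ce^{-(\kappa+\delta_2)n}. \tag{15}$$

### Cuts

There are at most $M_1n$ indices $(i,z)$ with $z\in\mathcal B_i$, where $M_1=2(2d+1)M$. Put $\lambda=\rho/60$ and $M'=M_1/\lambda$. For a constant $\Gamma$ chosen below, let $\delta_3$ be given by Lemma 2 with parameters $\Gamma,M'$. Call a radius *large* if it exceeds a constant $R$, which is chosen last.

Suppose that the cubes of large radius cross more than $\rho n/2$ planes of $I$. A finite family of intervals has a subcover that splits into two families of disjoint intervals. We can therefore select disjoint cubes with $\sum(2r_{i,z}+1)\ge\rho n/4$. Writing $s=r_{i,z}-1\ge R$, we have $\sum s\ge3\lambda n$.

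Call a triple $(i,z,s)$

- *crowded* if $|\mathcal B_i\cap\Lambda_s(z)|>M's$;
- *bad* if $Q_{M'}(z,s)>e^{-\delta_3s}$ in the field $h^i$;
- *regular* if it is neither.

The selected cubes are disjoint, so the crowded ones contribute less than $\lambda n$ to $\sum s$. Either the bad ones or the regular ones contribute at least $\lambda n$.

*Bad cubes.* Their centers lie in a connected set of at most $M_1n$ sites containing the origin. Disjoint cubes are bad independently. Summing over the set, the centers, the labels and the radii, Lemma 2 bounds the probability of this case by

$$2(2de)^{M_1n}\,e^{-\Gamma\lambda n/2}\Big(1+2\sum_{s\ge1}e^{-\Gamma s/2}\Big)^{M_1n}.$$

We fix $\Gamma$ so that this is at most $Ce^{-(\kappa+1)n}$. We require $R$ to be large enough for Lemma 2 to apply.

*Regular cubes.* Condition on the fields and the pattern. Let $Z$ be the sum of $r_{i,z}-1$ over all large radii for which $(i,z,r_{i,z}-1)$ is regular. By Eq. 11 and independence, the conditional expectation of $e^{\delta_3Z/2}$ is at most

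$$\Big(1+2\sum_{s\ge R}e^{-\delta_3s/2}\Big)^{M_1n}\le e^{\delta_3\lambda n/4},$$

once $R$ is large. So $Z\ge\lambda n$ has conditional probability at most $e^{-\delta_3\lambda n/4}$. By Eq. 14, its probability jointly with $E_I$ is at most $Ce^{-(\kappa+\delta_3\lambda/8)n}$.

Apart from these events and the one in Eq. 15, at least $\rho n/2$ necks in $I$ are crossed by no large cube. Condition also on which radii are large and on their values. The other radii remain independent, and each vanishes with probability at least $\zeta^2$.

The *window* of a plane consists of the $R$ levels on each side of it. Each index $(i,z)$ lies in $2R$ windows. So at most $\rho n/4$ planes have more than $8RM_1/\rho$ indices in their windows.

We can thus choose at least $\rho n/8R$ of the uncrossed necks with disjoint windows, each containing at most $8RM_1/\rho$ indices. No radius in such a window is large, since its cube would cross the neck. If all radii in the window vanish, the neck is a cut. These events are independent, and each has probability at least $\zeta^{16RM_1/\rho}$.

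The conditional probability of finding no cut is therefore at most $e^{-cn}$. A last use of Eq. 14 proves the Proposition. ∎

## 7 The Simple and Double Poles

Following Eq. 8, mark two sites $u,x$ with $x_1\ge u_1$. In ensemble I these are $u=0$ and $x\in\mathcal C_1$. In ensemble II they are $u\in\mathcal C_1$ and $x\in\mathcal C_2$.

Split the pattern, with its radii, at all cuts between the levels of $u$ and $x$. Either there is no such cut, or we obtain an initial piece, a sequence of middle pieces and a final piece. Assign the edge through each cut to the piece on its right. By section 5, the probability is the product of the weights of the pieces, and the pieces can be chosen freely.

Each piece has a displacement $(n,\mathbf y)$, measured between $u$, the left ends of the cut edges, and $x$. Sum the weights multiplied by $t^ne^{i\mathbf k\cdot\mathbf y}$. In ensemble I, denote the sums for uncut patterns and for initial, middle and final pieces by $\Phi_0$, $\Phi_L$, $\Phi$ and $\Phi_R$.

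In ensemble II, the cluster passing through a cut is $\mathcal C_1$ if the origin lies to its right, and $\mathcal C_2$ if the origin lies to its left. So exactly one piece contains the origin and parts of both clusters. We mark the corresponding sums with a star. Every other piece contains a single cluster in fields with the original law. The lexicographic order is translation invariant, so such a piece has the same weight as in ensemble I. Hence

$$\sum_{x_1\ge0}G(x)\,t^{x_1}e^{i\mathbf k\cdot x_\perp}=4\Big[\Phi_0+\frac{\Phi_L\Phi_R}{1-\Phi}\Big], \tag{16}$$

$$\sum_{x_1\ge0}D(x)\,t^{x_1}e^{i\mathbf k\cdot x_\perp}=16\beta^2h_r^2\Big[\Phi_0^*+\frac{\Phi_L^*\Phi_R+\Phi_L\Phi_R^*}{1-\Phi}+\frac{\Phi_L\Phi^*\Phi_R}{(1-\Phi)^2}\Big]. \tag{17}$$

All eight series converge beyond $|t|=e^\kappa$. To see this, note that a piece of length $n$ has at least $n-1$ consecutive planes without a cut. It can be completed to a marked pattern by attaching fixed one-site end pieces of positive weight. A pattern has at most $|U|^2$ markings, and $|\mathbf y|\le|U|$. When $|U|\le Mn$, the run of planes has $O(n)$ possible positions.

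The Proposition and Lemma 1 thus bound the total weight of pieces of length $n$, with any fixed power of $|\mathbf y|$ inserted, by $Ce^{-(\kappa+\delta/2)n}$. The series are analytic in $t$ for $|t|<e^{\kappa+\delta/2}$ and smooth in $\mathbf k$.

Every valid pattern with all radii zero has positive weight. In particular, the following pieces occur:

- a middle piece with one cluster site and displacement $(1,\mathbf 0)$;
- for each $j\ge2$, a middle piece with cluster sites $0,\ e_1,\ e_1+e_j,\ 2e_1+e_j$ and displacement $3e_1+e_j$;
- a starred middle piece in which the two clusters have the sites $\{-e_1,0\}$ and $\{0,e_1\}$.

Set $\mathbf k=0$. All coefficients are then nonnegative. By Eq. 9, the series in Eq. 16 has radius of convergence exactly $e^\kappa$, which forces $\Phi(e^\kappa,0)=1$. The piece of length one excludes any other solution of $\Phi=1$ with $|t|\le e^\kappa$. The zero of $1-\Phi$ is simple, because $\mu=t\,\partial_t\Phi>0$ there.

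In a slightly larger disk, Eq. 16 therefore has only a simple pole and Eq. 17 only a double pole, both at $t=e^\kappa$. Cauchy's formula gives Eq. 4, after $\delta$ is decreased, with

$$a=\frac{4\Phi_L\Phi_R}{\mu},\qquad b=\frac{16\beta^2h_r^2\,\Phi_L\Phi^*\Phi_R}{\mu^2}. \tag{18}$$

The series here are evaluated at $(e^\kappa,0)$, and both amplitudes are strictly positive.

Equation 5 follows from $G_{-n}=G_n$, $D_{-n}=D_n$, the identity

$$\sum_{n\in\mathbb Z}e^{-\kappa|n|}e^{iqn}=\frac{2\sinh\kappa}{\hat q^2+\hat\kappa^2},$$

and its derivative with respect to $\kappa$.

It remains to prove Eq. 6. For $|t|\le e^\kappa$, the equation $\Phi(t,\mathbf k)=1$ requires $|t|=e^\kappa$ and that every term be positive. The pieces listed above then force $t=e^\kappa$ and $\mathbf k=0$ modulo $2\pi$. By compactness, wave vectors outside a small neighborhood of zero contribute an exponentially smaller amount.

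Within that neighborhood there is a single simple zero $t(\mathbf k)$, smooth in $\mathbf k$. It is the pole of Eq. 16, so it inherits the lattice symmetries of $G$. Thus

$$\ln t(\mathbf k)=\kappa+c_\perp|\mathbf k|^2+O(|\mathbf k|^3).$$

Differentiating $\Phi(t(\mathbf k),\mathbf k)=1$ twice gives $2c_\perp\mu=-\partial_{k_j}^2\Phi(e^\kappa,0)$. This is positive because some piece has a transverse displacement in direction $j$.

The coefficients of $t^n$ in Eqs. 16 and 17 have leading terms $a(\mathbf k)\,t(\mathbf k)^{-n}$ and $b(\mathbf k)\,n\,t(\mathbf k)^{-n}$. The amplitudes are continuous and equal $a$ and $b$ at $\mathbf k=0$. Integration over $\mathbf k$ by Laplace's method gives Eq. 6. This completes the proof of the Theorem. ∎

## 8 Conclusions

Wherever the boundary influence decays exponentially, the two terms of Eq. 2 are the exact leading singularities of the RFIM structure factor along an axis. The use of one width for both terms is justified. The squared Lorentzian arises because the field at which the two responses meet can lie anywhere between the two spins, which gives the factor $n$ in Eq. 4.

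Its amplitude never vanishes. This includes the Gaussian model for $d=2$ at every positive temperature, although the theorem does not say that the term is large enough to be seen in a given experiment. The structure factor also cannot be a positive superposition of Lorentzians, since that would make $e^{\kappa n}(G_n+D_n)$ bounded. Nor can its leading singularity be a Lorentzian raised to a fractional power. For $d=3$, the connected correlation decays along an axis as $e^{-\kappa r}/r$ and the disconnected one as $e^{-\kappa r}$.

Several parts of the problem raised in [3] remain open. Our estimates are not uniform as $T\to T_c$, so they give neither the exponents nor the critical scaling function. The remainder in Eq. 5 is expected to matter there for $q\gg\kappa$. For $d=3$, Eq. 3 is expected to hold at all temperatures above the transition, but we have not proved this. The ordered phase is outside the assumption. Finally, the proof concerns Eq. 1, and its application to dilute antiferromagnets relies on the usual universality argument [2].
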